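# Hölder continuity of Monge–Ampère potentials across klt singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact normal Hermitian space, every bounded solution of a complex Monge–Ampère equation with $L^p$ density, $p>1$, is Hölder continuous near every singular point of klt type. No curvature, smoothability, projectivity or Kähler assumption is needed. On spaces of klt type the estimate is uniform for metrics degenerating on a resolution. As an application we prove, in all dimensions, the diameter bound conjectured by Tosatti and Weinkove for the Chern–Ricci flow on minimal models of general type.

## 1. Introduction

Let $Y$ be a compact connected normal complex space of dimension $n$ with a Hermitian metric $\omega$. Let $d_Y$ be a distance that is locally bi-Lipschitz to the Euclidean distance in local embeddings. We study bounded $\omega$-plurisubharmonic ($\omega$-psh) functions satisfying
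$$(\omega+dd^c\varphi)^n\le f\,\omega^n,\qquad f\in L^p(\omega^n),\quad p>1. \tag{1.1}$$

**Previous results.** If $Y$ is smooth, $\varphi$ is Hölder continuous, by Kołodziej [Ko] and Kołodziej–Nguyen [KN]. On singular spaces, bounded solutions were constructed in [EGZ, GL], and they are locally Hölder on the regular locus [D+, Da]. Continuity at singular points is due to Dinew–Zhang [DZ] and Cho–Choi [CC] in the Kähler case, and to Dang [Da] for Hermitian log terminal spaces. Do–Vu [DV] obtained logarithmic moduli of continuity under further hypotheses.

Hölder estimates at general klt singularities have so far required curvature hypotheses. Guo–Kołodziej–Song–Sturm [GKSS] treat smoothable projective varieties under a Ricci lower bound. Guo–Song–Sturm announce an estimate for Kähler metrics whose completion is an RCD space [GSS1], and they prove the RCD property for Kähler–Einstein metrics [GSS2]. These results do not cover arbitrary $L^p$ densities.

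**New results.** A point of $Y$ is *of klt type* if some neighbourhood $U$ carries an effective $\mathbb Q$-divisor $\Delta$ with $(U,\Delta)$ klt. We say that $Y$ is of klt type if all its points are.

**Theorem A.** *Let $Y_0\subset Y$ be a compact set of points of klt type. There is $\alpha=\alpha(Y,\omega,Y_0,p)>0$ such that every bounded $\omega$-psh solution of (1.1) satisfies*
$$|\varphi(y)-\varphi(y')|\le C\,d_Y(y,y')^\alpha\qquad(y,y'\in Y_0).$$
*The constant $C$ depends only on the same data and an upper bound for $\|f\|_p$. In particular, if $Y$ is of klt type, then $\varphi$ is Hölder continuous on all of $Y$.*

**Theorem B.** *Let $Y$ be of klt type, and let $\pi':X'\to Y$ be a bimeromorphic holomorphic map from a compact Hermitian manifold $(X',\omega')$. Put $\vartheta_s=\pi'^*\omega+s\omega'$. The bounded $\vartheta_s$-psh functions with*
$$\sup\varphi=0,\qquad(\vartheta_s+dd^c\varphi)^n\le f\omega'^n,\qquad \|f\|_p\le C_0$$
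*are bounded in $C^\alpha(X')$ for some $\alpha>0$, uniformly in $s\in[0,1]$.*

**Corollary C.** *Let $Y$ be of klt type and let $\varphi$ be as in Theorem A. If $T=\omega+dd^c\varphi$ is a smooth metric on a nonempty Zariski open set $Y^\circ\subset Y_{\rm reg}$, then its length distance on $Y^\circ$ satisfies $d_T\le Cd_Y^{\alpha}$ for some $\alpha>0$.*

Kähler–Einstein metrics on klt pairs satisfy $T\ge\omega/C$ by [C+, Theorem 1.1]. Their metric completions are therefore bi-Hölder homeomorphic to $Y$.

**Corollary D.** *Let $X'$ be a compact complex manifold with $K_{X'}$ nef and big. Let $\omega(t)$ solve the normalized Chern–Ricci flow $\partial_t\omega=-\mathrm{Ric}(\omega)-\omega$ from any Hermitian metric $\omega_0$. There are $C,\alpha>0$ with $d_{\omega(t)}\le Cd_{\omega_0}^\alpha$ for all $t\ge0$. Hence the diameters are uniformly bounded and the flow is Gromov–Hausdorff precompact.*

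This proves the diameter assertion of [TW, Conjecture 4.1]. Sun proved that conjecture for surfaces [S2], and for initial metrics that are Kähler near the null locus [S1]. We do not identify the Gromov–Hausdorff limit. We also leave open Theorem A at points that are not of klt type.

**Method.** Regularizing $\varphi$ on a resolution loses positivity, and the usual repair uses a barrier with poles over the singular set. This is why the method of [D+, Da] stops at the regular locus. We use these poles instead as the weight in an Ohsawa–Takegoshi extension. If $\varphi$ is too steep at a klt point, the extension is a very concentrated holomorphic function (§§7–8). But stability of the equation forces a polynomial bound on weighted Bergman kernels (§6), which forbids such concentration.

## 2. Notation and tools

We write $dd^c=i\partial\bar\partial$. Fix a resolution $\pi:X\to Y$ obtained by blow-ups, and put $\theta=\pi^*\omega$. There are a Hermitian metric $\omega_X$ and a function $\psi_0\le0$, with logarithmic poles along an effective $\mathbb Q$-divisor, such that
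$$\theta+dd^c\psi_0\ge\omega_X .$$
The fibres of $\pi$ are connected, and we identify $\mathrm{PSH}(X,\theta)$ with $\mathrm{PSH}(Y,\omega)$. For a function $\varphi$ on $X$ put
$$\varphi^t(x)=\sup\{\varphi(x'):d_X(x,x')\le t\}.$$

The letters $A,N$ denote large constants and $a$ a small positive constant. They depend only on the background geometry and on the exponent $\gamma$ of §3. Constants $C$ may also depend on the bound $M$ of §3. All may change from one occurrence to the next.

A *chart* $U\subset Y$ is the intersection of a Euclidean ball with an analytic subset of a larger ball, on which $\omega$ extends to a Hermitian form. We write $z$ for the ambient coordinates and $\beta=dd^c|z|^2$. A psh function on a Stein space is a decreasing limit of smooth strictly psh functions [FN, Theorem 5.5].

**Hörmander's estimate.** Let $\mu\ge\omega^n/A$ be a volume form on a chart $U$ that is smooth, with $\mathrm{Ric}\,\mu\ge0$, outside a nowhere dense analytic set. Removing the zero set of a suitable holomorphic function gives a dense Stein manifold $U^\circ\subset U$ on which $\mu$ is smooth. Suppose $dd^c\phi\ge\Theta$ on a Stein open subset of $U^\circ$, where $\Theta$ is a continuous positive form. By [De1], for $\bar\partial$-closed $g$ the minimal solution of $\bar\partial v=g$ satisfies
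$$\int|v|^2e^{-\phi}d\mu\le\int|g|^2_\Theta\, e^{-\phi}d\mu. \tag{2.1}$$
By normality, holomorphic functions in $L^2(U^\circ,\mu)$ extend to $U$.

**Definable sets.** "Definable" means globally subanalytic, with $X$ embedded real analytically in a Euclidean space. We use three standard facts [DM]: first-order definitions preserve definability; the Łojasiewicz inequality holds; and a definable function tending to $0$ as $r\to0^+$ is bounded by a positive power of $r$ near $0$. For example,
$$\operatorname{dist}\big((x,x'),X\times_YX\big)\le A\,d_Y(\pi x,\pi x')^a. \tag{2.2}$$
The next lemma turns pointwise estimates into uniform ones.

**Lemma 2.1.** *Let $S$ be compact and definable, and let $h:S\to[1,\infty)$ be definable, possibly not locally bounded. For every $a>0$ there are $a',A>0$ such that, for all $x\in S$ and $r\in(0,1]$, some $x'\in S$ satisfies*
$$h(x')\,(r+|x-x'|)^a\le Ar^{a'} .$$

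*Proof.* We may take $a$ rational. Then $g(r)=\sup_x\inf_{x'}h(x')(r+|x-x'|)^a$ is definable and bounded. Given $\varepsilon>0$, cover $S$ by finitely many balls $B(x_i,r_i)$ with $x_i\in S$ and $h(x_i)(2r_i)^a<\varepsilon$. Then $g(r)\le\varepsilon$ for $r\le\min r_i$. So $g(r)\to0$, and hence $g(r)=O(r^{a'})$. ∎

## 3. Stability

In §§3–4, $\vartheta$ is a smooth form with $\theta\le\vartheta\le A\omega_X$. These two sections use only that $\theta$ is semipositive and big.

**Definition.** Let $0<\gamma\le1$. A function $\varphi\in\mathrm{PSH}(X,\vartheta)$ is *$(M,\gamma)$-stable* if $|\varphi|\le M$ and, for all $\delta\in(0,1]$ and $\psi\in\mathrm{PSH}(X,\vartheta)$,
$$\psi\le\varphi^\delta\ \Longrightarrow\ \psi\le\varphi+M\delta^\gamma .$$

Hölder continuous functions are clearly stable. We will prove the converse at klt points. The equation enters only through the next lemma, whose proof follows Dang [Da, §3].

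**Lemma 3.1.** *Let $\varphi$ be bounded and $\vartheta$-psh, with $\sup\varphi=0$ and $(\vartheta+dd^c\varphi)^n\le f\omega_X^n$. Then $\varphi$ is $(M,\gamma)$-stable, with $\gamma=\gamma(n,p)$ and $M$ controlled by $\|f\|_p$.*

*Proof.* We use two results from [GL] and [BGL, Lemmas 4.5 and 4.2].

* For $q>1$ there is $\varepsilon_q>0$ such that, if $g\ge0$ and $\|g\|_q\le1$, some $\theta$-psh $v$ with $-1\le v\le0$ satisfies $(\theta+dd^cv)^n\ge\varepsilon_qg\,\omega_X^n$.
* If $u,u'$ are bounded and $\vartheta$-psh, and $(\vartheta+dd^cu)^n\le\frac12(\vartheta+dd^cu')^n$ on $\{u<u'\}$, then $u\ge u'$.

Fix $1<q<p$ and put $\gamma'=(1/q-1/p)/n$. Let $\psi$ be $\vartheta$-psh, and let $E=\{\psi>\varphi\}$ have volume $|E|$. If $|E|=0$, then $\psi\le\varphi$. Otherwise, since $\|1_Ef\|_q\le\|f\|_p|E|^{n\gamma'}$, there is $v$ as above with
$$\lambda^n(\theta+dd^cv)^n\ge2\cdot1_Ef\,\omega_X^n,\qquad\lambda=C|E|^{\gamma'}.$$
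Here $C$ depends only on a bound for $\|f\|_p$ and the background data. If $\lambda\le1/4$, set $u'=(1-\lambda)\max(\psi,\varphi)+\lambda(v+\inf\varphi)$. Then $\{\varphi<u'\}\subset E$, so the second result gives $u'\le\varphi$. Hence
$$\psi-\varphi\le\tfrac43\lambda\,(1+\operatorname{osc}\varphi). \tag{3.1}$$

First take $\psi=-L$, a large constant. Since $\|\varphi\|_1\le A$, we have $|E|\le A/L$, and (3.1) gives $\operatorname{osc}\varphi\le(3L+1)/2$.

Next, $\|\varphi^\delta-\varphi\|_1\le C\delta^{1/2}$. Indeed, the supremum of a bounded psh function on a coordinate ball of radius $\delta$ exceeds its mean on the concentric ball of radius $\sqrt\delta$ by at most $C\sqrt\delta$, and Fubini's theorem gives the claim. So if $\psi\le\varphi^\delta$, the set $\{\psi-\delta^{1/4}>\varphi\}$ has volume at most $C\delta^{1/4}$. For small $\delta$, (3.1) now gives the assertion with $\gamma=\gamma'/4$. For the remaining $\delta$, enlarge $M$. ∎

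## 4. Regularization

We need a variant of the Demailly–Kiselman regularization used in [D+]. Fix finitely many coordinate balls $\{|x^{(i)}|<4\}$ on $X$ whose unit balls cover $X$. For bounded $\vartheta$-psh $\varphi$, for $|x^{(i)}|\le3$, and for $t$ at most a fixed small $\delta_0$, put
$$m_i(x,t)=\sup_{|h|\le t}\varphi(x+h)+At .$$
Then
$$\varphi^{t/A}\le m_i(\cdot,t)\le\varphi^{At}+At. \tag{4.1}$$
For $c\ge0$ and $0<\delta\le\delta_0$ define
$$R=\inf_{0<t\le\delta}\big(\varphi^t+c\log(\delta/t)\big),\qquad\text{so that }\ \varphi\le R\le\varphi^\delta .$$

**Lemma 4.1.** *The function $m_i(x,t)$ is increasing and convex in $\log t$, and tends to $\varphi(x)$ as $t\to0$. There is a quasi-psh function $\Phi$ on $X$ with*
$$|\Phi-R|\le A(c+\delta),\qquad\vartheta+dd^c\Phi\ge-A(c+\delta)\,\omega_X .$$

*Proof.* For $|h|\le1$ and $|\zeta|<\delta$, the pullback of $\vartheta$ under $(x,\zeta)\mapsto x+\zeta h$ is at most
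$$\vartheta(x)+A\delta\,\omega_X+A\delta^{-1}i\,d\zeta\wedge d\bar\zeta .$$
Also $dd^c|\zeta|\ge(4\delta)^{-1}i\,d\zeta\wedge d\bar\zeta$. Taking the supremum over $h$ shows that $m_i(x,|\zeta|)$ is $(\vartheta+A\delta\omega_X)$-psh in $(x,\zeta)$. This gives the convexity, and the limit follows from upper semicontinuity.

By Kiselman's minimum principle [Ki], applied locally in $x$,
$$R_i=\inf_{0<t<\delta}\big(m_i(\cdot,t)+c\log(\delta/t)\big)$$
is $(\vartheta+A\delta\omega_X)$-psh. By (4.1), $|R_i-R|\le A_0(c+\delta)$ for a fixed $A_0$. Put
$$\Phi=\max_{i:\,|x^{(i)}|\le2}\Big(R_i+A_0(c+\delta)\big(1-|x^{(i)}|^2\big)\Big).$$
The $i$-th term does not contribute near $|x^{(i)}|=2$, so $\Phi$ has the required properties. ∎

## 5. From balls in $X$ to balls in $Y$

The image of a small ball in $X$ can be very thin in $Y$. It nevertheless controls psh functions on a ball in $Y$. This is a uniform inequality of Izumi type, valid for every normal $Y$.

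**Proposition 5.1.** *For all bounded $\omega$-psh $\varphi$, all $x\in X$ and all small $r$,*
$$\sup_{B(\pi(x),r)}\varphi\le\varphi^{\rho}(x)+\rho,\qquad\rho=Ar^a .$$

*Proof.* **Step 1: curves.** Let $\Gamma\subset\mathbb P^L$ be an irreducible curve of degree at most $D$, let $x'\in\Gamma$, and let $d$ be the chordal distance. We claim that there are $e=e(D)$, forms $P=(P_1,P_2)$ of degree $e-1$, a form $Q$ of degree $e$ not identically zero on $\Gamma$, and $h\ge2$, such that
$$|Q(\xi)|\le|\xi|\,|P(\xi)|\le h\,d([\xi],x')^{-e}\,|Q(\xi)|\qquad([\xi]\in\Gamma). \tag{5.1}$$

The normalization $\tilde\Gamma$ has genus at most $D^2$. Choose $\tilde x'$ over $x'$ and put $l=2D^2+D$. By Riemann–Roch, $\mathcal O(l\tilde x')\otimes\mathcal O(-1)$ is generated by two sections $\sigma_1,\sigma_2$.

Let $\mathcal V_j\subset H^0(\tilde\Gamma,\mathcal O(j))$ consist of the restrictions of forms of degree $j$. A birational projection to a plane curve shows that $\mathcal V_j$ has codimension at most $D^2$ for $j\ge D$. So requiring $Q\sigma_1,Q\sigma_2\in\mathcal V_{e-1}$ imposes at most $2(l+D^2)$ linear conditions on $Q\in\mathcal V_e$. Since $\dim\mathcal V_e>e$, there is a nonzero solution for $e=2(l+D^2)$. Taking $P_j=Q\sigma_j$ and rescaling $P$ gives (5.1).

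Let $v$ be a bounded $\omega_{FS}$-subharmonic function on $\Gamma$. Then $v+\log(|\xi|^2|P|^2/|Q|^2)$ is subharmonic on $\tilde\Gamma\setminus\{\tilde x'\}$. The maximum principle gives
$$\sup_\Gamma v\le\sup_{\Gamma\cap\bar B(x',\delta)}v+2\log(h\delta^{-e}). \tag{5.2}$$

**Step 2: curves in a fibre.** Cover $Y$ by finitely many charts over which $X$ embeds in $U\times\mathbb P^L$. Suppose that $\Gamma$ lies in a fibre of $\pi$ and that $x\in\Gamma$. Given $r\ll\delta$, apply Lemma 4.1 with $c$ equal to the right derivative of $m_i(x,t)$ with respect to $\log t$ at $t=Ar$. Convexity and (4.1) give
$$\Phi(x)\ge\varphi^r(x)+c\log(\delta/r)-A(c+\delta).$$
Since $\theta|_\Gamma=0$, we may apply (5.2) to $\Phi/(A(c+\delta))$. As $R\le\varphi^\delta$, we obtain
$$\Phi(x)\le\varphi^{A\delta}(x')+A(c+\delta)\log(h/\delta).$$
Choose $\delta=hr^{1/N}$ with $N$ large. Then $c\log(\delta/r)$ absorbs all other terms containing $c$. Therefore
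$$\varphi^r(x)\le\varphi^\rho(x')+\rho,\qquad\rho=Ah^Nr^a, \tag{5.3}$$
whenever this $\rho$ is below a fixed small constant.

**Step 3: uniformity.** The fibres of $\pi$ are connected and are cut out by forms of bounded degree. By Bézout's theorem their components are bounded in number and degree. Two general points of a positive-dimensional component lie on an irreducible curve obtained as a linear section. Passing to limits in the Chow variety, we find $D$ such that any two points $x,x'$ of a fibre are joined by a chain of at most $D$ irreducible curves of degree at most $D$ in that fibre.

Let $h(x,x')$ be one plus the infimum of those $h\ge2$ for which some such chain satisfies (5.1) at the endpoint of each link. This function on $X\times_YX$ is finite by Step 1. It is definable, because curves and forms of bounded degree make up semialgebraic families. Iterating along the chain gives (5.3) with $h=h(x,x')$ and new constants.

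Now let $d_Y(\pi x_1,\pi x)\le r$. By (2.2) and Lemma 2.1 there are $(\tilde x_1,\tilde x)\in X\times_YX$ and $r'>0$ such that $(\tilde x_1,\tilde x)$ is within $r'$ of $(x_1,x)$ and $h(\tilde x_1,\tilde x)^N(r')^a\le Ar^{a'}$. Then (5.3) gives
$$\varphi(x_1)\le\varphi^{r'}(\tilde x_1)\le\varphi^{Ar^{a'}}(x)+Ar^{a'} .\qquad∎$$

## 6. A polynomial bound for Bergman kernels

Fix an integer $m\ge1$. On a chart, choose generators $\sigma_j$ of the reflexive sheaf $\mathcal O(-mK_Y)$ and put $\mu=(\sum|\sigma_j|^2)^{-1/m}$. This is a smooth volume form on the regular locus with $\mathrm{Ric}\,\mu\ge0$. Pairing the $\sigma_j$ with the forms $(dz_{i_1}\wedge\dots\wedge dz_{i_n})^{\otimes m}$ shows that $\mu\ge\omega^n/A$. Different choices give comparable measures, and we also write $\mu$ for a global measure comparable to all of them.

**Proposition 6.1.** *Let $\varphi\in\mathrm{PSH}(X,\theta)$ be $(M,\gamma)$-stable. For real $k\ge A$, for $y\in Y$, and for $F$ holomorphic on $B(y,1/k)$,*
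$$|F(y)|^2e^{-k\varphi(y)}\le Ck^N\int_{B(y,1/k)}|F|^2e^{-k\varphi}d\mu .$$

*Proof.* Let $\kappa(y)$ be the supremum of $|F(y)|^2$ over those $F$ for which the integral is at most $1$. We show that $\log\kappa$ is within a bounded distance of a global $(k+A)\omega$-psh function, and then apply stability.

**Step 1: a crude bound.** Locally on $X$ we have $\pi^*\mu\ge|J|^2\omega_X^n$ for a holomorphic function $J\not\equiv0$. The mean of $\log|J|^2$ on a ball of radius $\delta$ is at least $-A\log(1/\delta)$. The submean inequality for $\log|F\circ\pi|^2$ and Jensen's inequality therefore give
$$\log\kappa\circ\pi\le k\varphi^\delta+N\log(1/\delta)\qquad\text{for }\delta\le1/(Ak). \tag{6.1}$$
The same argument shows that $L^2$-bounded families of holomorphic functions on a chart are normal.

**Step 2: curvature.** Take finitely many charts $U_i=\{|z|<3\}$ whose unit balls cover $Y$. On $U_i$ put $\phi=k\varphi+k^2|z|^2$, so that
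$$dd^c\phi\ge\Theta:=k^2\beta-k\omega\ge k^2\beta/2 .$$
Let $K_i$ be the Bergman kernel, on the diagonal, of $\mathcal O(U_i)\cap L^2(e^{-\phi}\mu)$. We claim that $v_i=\log K_i-k^2|z|^2$ is $(k+A)\omega$-psh. The calculation is in the spirit of [Be].

Since $\log K_i$ is psh, it suffices to check this at regular points $y$ with $K_i(y)>0$. Let $s$ have norm one and satisfy $|s(y)|^2=K_i(y)$. Then $s$ is orthogonal to the functions vanishing at $y$, and $\nu=|s|^2e^{-\phi}\mu$ is a probability measure.

Let $\ell$ be an affine function with $\ell(y)=0$. Then $\bar\ell s$ is orthogonal to all $L^2$ holomorphic functions, so (2.1) gives
$$\int|\ell|^2d\nu\le\int|d\ell|^2_{\Theta(z)}\,d\nu(z),$$
where the norm may be taken in the ambient space. In particular $\int|z-y|^2d\nu\le Ak^{-2}$. Since $|d\ell|^2_{\Theta(z)}\le(1+A|z-y|/k)\,|d\ell|^2_{\Theta(y)}$, it follows that
$$\int|\ell|^2d\nu\le(1+Ak^{-2})\,|d\ell|^2_{\Theta(y)} .$$
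Complete $s$ and $\ell s/\|\ell s\|$ to an orthonormal basis. For $\xi\in T_yY$ this gives
$$dd^c\log K_i(\xi,\bar\xi)\ge|d\ell(\xi)|^2\Big/\int|\ell|^2d\nu .$$
Choosing $d\ell$ dual to $\xi$ with respect to $\Theta(y)$, we get $dd^c\log K_i\ge\Theta-A\beta$. This proves the claim.

**Step 3: localization.** We claim that $\kappa/A\le e^{v_i}\le A\kappa$ on $\{|z|\le2\}$. Multiplying by the exponential of an affine function shows that
$$e^{v_i(y)}=\sup\Big\{|F(y)|^2:\int_{U_i}|F|^2e^{-k\varphi-k^2|z-y|^2}d\mu\le1\Big\}.$$
The upper bound follows by restriction to $B(y,1/k)$.

Conversely, let $F$ compete for $\kappa(y)$. Let $\chi$ be a cutoff supported in $B(y,1/k)$, equal to $1$ on $|z-y|\le1/(Ak)$, with $|d\chi|\le Ak$. Solve $\bar\partial F'=F\bar\partial\chi$ with the weight
$$k\varphi+k^2|z-y|^2+n\log\frac{|z-y|^2}{|z-y|^2+4nk^{-2}} .$$
Its curvature is at least $k^2\beta/4$. The last term is negative, and it is uniformly bounded on the support of $d\chi$. By (2.1), $\chi F-F'$ has norm at most $A$. Moreover $F'(y)=0$, because $|z-y|^{-2n}\omega^n$ is not integrable at $y$. This proves the lower bound.

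**Step 4: gluing.** As in [De2] and Lemma 4.1, the function
$$v=\max_{i:\,|z^{(i)}|\le2}\big(v_i+A(1-|z^{(i)}|^2)\big)$$
is $(k+A)\omega$-psh on $Y$ and satisfies $\kappa/A\le e^v\le A\kappa$. Take $\delta=k^{-1/\gamma}/A$ in (6.1). Then
$$\frac{v-N\log k-C}{k+A}\le\varphi^\delta .$$
Stability gives $v\le k\varphi+N\log k+C$, which is the proposition. ∎

## 7. Extension from a klt point

Let $(U,\Delta)$ be klt, where $U$ is a small chart around a point $y_0$. Let $\Omega$ generate $m(K_U+\Delta)$, and put $\mu_\Delta=|\Omega|^{2/m}$. This measure is finite, and its Ricci form vanishes outside an analytic set. Since $\Delta\ge0$, the inverse $\Omega^{-1}$ is a section of $\mathcal O(-mK_Y)$. Hence
$$\mu\le A\mu_\Delta. \tag{7.1}$$

We first prove the form of the Ohsawa–Takegoshi theorem that we need, by the method of Berndtsson–Charpentier [BC] and Chen [Ch].

**Lemma 7.1.** *Let $y\in U$, and let $u$ be smooth and psh near $\bar U$. Let $\Psi\le-1$ be such that $u+\Psi$ is psh, $\Psi(y)=-\infty$, and $\Psi$ is bounded outside each neighbourhood of $y$. Assume that $e^{-\Psi}$ is not $\mu_\Delta$-integrable near $y$, and that*
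$$I:=\limsup_{t\to\infty}e^t\mu_\Delta\{\Psi<-t\}<\infty .$$
*Then there is $F\in\mathcal O(U)$ with $F(y)=1$ and $\int_U|F|^2e^{-2u}d\mu_\Delta\le40\,I\,e^{-2u(y)}$.*

*Proof.* Fix a large $t$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,-t-1]$, $\chi=0$ on $[-t,\infty)$, and $|\chi'|\le2$. Define $\eta(s)$ for $s\le0$ by $\eta(0)=2$ and $\eta'=\chi-1-e^s$. Put $h=-\log\eta$. Then
$$2\le\eta\le3+\min(|s|,t+1),\qquad0<h'\le1,\qquad h''=h'^2+(|\chi'|+e^s)/\eta .$$

Exhaust $U^\circ$ by relatively compact Stein open sets $\Omega_j$. Choose smooth strictly psh functions $w_j\downarrow u+\Psi$ with $\Psi_j:=w_j-u\le0$ on $\Omega_j$. Below, $\chi,\eta,h$ and their derivatives are evaluated at $\Psi_j$. Put $\nu=e^{-2u-\Psi_j}\mu_\Delta$. Then
$$\int_{\Omega_j}|\chi'|\,d\nu\le I_t:=2e^{t+1}\int_{\{\Psi<-t\}}e^{-2u}d\mu_\Delta .$$
The weight $\phi=2u+\Psi_j+h$ satisfies
$$dd^c\phi=(1-h')\,dd^cu+(1+h')\,dd^cw_j+h''\,i\partial\Psi_j\wedge\bar\partial\Psi_j>h''\,i\partial\Psi_j\wedge\bar\partial\Psi_j .$$

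Let $v$ be the $L^2(\nu)$-minimal solution of $\bar\partial v=\bar\partial\chi$ on $\Omega_j$. Applying (2.1) with weight $\phi$, and using minimality, gives
$$\int|v|^2d\nu\le(t+4)^2I_t. \tag{7.2}$$
The function $ve^h$ is orthogonal to the holomorphic functions for the weight $\phi$. So (2.1) also gives
$$\int\frac{|v|^2}{\eta}\,d\nu\le\int\frac{|\chi'+h'v|^2}{\eta h''}\,d\nu .$$
By Cauchy–Schwarz, $|\chi'+h'v|^2\le(h'^2+|\chi'|/\eta)(|v|^2+\eta|\chi'|)$. Substituting this yields
$$\int\frac{|v|^2e^{\Psi_j}}{\eta^2h''}\,d\nu\le I_t .$$
On $\{\Psi>-t\}$ we have $\chi=0$ and $\eta^2h''=\eta'^2+\eta e^{\Psi_j}\le7$.

Let $j\to\infty$. A subsequence of the holomorphic functions $\chi-v$ converges to some $F_t\in\mathcal O(U)$ with
$$\int_{\{\Psi>-t\}}|F_t|^2e^{-2u}d\mu_\Delta\le7I_t .$$
By (7.2) and Fatou's lemma, $|F_t-\chi(\Psi)|^2e^{-\Psi}$ is integrable. Hence $F_t(y)=1$.

Finally let $t\to\infty$. The $F_t$ are locally uniformly bounded on $U\setminus\{y\}$, hence on $U$ by the maximum principle. Since $\limsup I_t\le2e\,Ie^{-2u(y)}$, any limit $F$ has the required properties. ∎

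The next lemma constructs the weights. It is the place where the klt condition is essential.

**Lemma 7.2.** *After shrinking $U$, there are a compact definable neighbourhood $V\subset U$ of $y_0$ and a definable function $H:V\to[2,\infty)$ such that each $y\in V$ satisfies (a) or (b).*

*(a) $\psi_0(y)\ge-A\log H(y)$.*

*(b) There are $\varepsilon\in[1/A,A]$, $b>0$, and a psh function $\psi_1\le0$ on $U$ with $\psi_1(y)=-\infty$, having the following property. For $\Lambda\in\mathbb R$ put*
$$W_t=\big\{\max(\varepsilon\psi_0+\psi_1+\Lambda,\ b\log|z-y|^2)<-t\big\}.$$
*Then $\liminf_{t\to\infty}e^t\mu_\Delta(W_t)>0$, and for $\Lambda\ge0$,*
$$\limsup_{t\to\infty}e^t\mu_\Delta(W_t)\le H(y)^Ne^{-\Lambda/A}.$$

*Proof.* By Noetherian induction it suffices to prove the following. Every irreducible analytic germ $Z$ at $y_0$ has a proper subgerm $Z'$, possibly empty, such that the assertion holds on $Z\setminus Z'$ with $H=2+1/\operatorname{dist}(\cdot,Z')$. Only finitely many germs occur, so we may shrink $U$ at each stage.

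For $Z=U$, take $Z'=\{\psi_0=-\infty\}$. Then (a) follows from the Łojasiewicz inequality. From now on let $l=\dim Z<n$.

**Choice of the weight.** We use the standard tie-breaking argument. Blow up $X$ further over $U$ to get $\tilde\pi:\tilde U\to U$ with a simple normal crossing divisor $\sum E_i$. We require this divisor to contain the exceptional locus and the preimages of $\Delta$, of $Z$ and of the poles of $\psi_0$. We also require $\mathcal I_Z\mathcal O_{\tilde U}=\mathcal O(-D_Z)$ for a divisor $D_Z$. In coordinates with $E_i=\{x_i=0\}$, the klt condition reads
$$\tilde\pi^*\mu_\Delta\asymp\prod|x_i|^{2\lambda_i-2}\,dV,\qquad\lambda_i>0 .$$

Let $D_0$ be the polar divisor of $\psi_0$ on $\tilde U$. Let $D_1$ be a $\mathbb Q$-divisor with positive coefficients along all the $E_i$, and no other components, such that $-D_1$ is relatively ample. Both $D_Z$ and $D_1$ are polar divisors of psh functions on $U$: use generators of $\mathcal I_Z$, and sections generating a multiple of $-D_1$.

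For small $\eta>0$, let $\sum d_iE_i$ be the multiple of $D_Z+\eta(D_0+D_1)$ for which
$$\min\{\lambda_i/d_i:\tilde\pi(E_i)\supset Z\}=1 .$$
Since $\eta$ is small, the minimum is attained only on components of $D_Z$. After slightly increasing one coefficient of $D_1$ and renormalizing, it is attained on a single component $E_0$, and $\tilde\pi(E_0)=Z$. We obtain a function $\psi=\varepsilon\psi_0+\psi_1$, with $\psi_1\le0$ psh and $\psi_1|_Z=-\infty$, such that
$$\psi\circ\tilde\pi=\sum d_i\log|x_i|^2+O(1).$$

Let $Z'$ contain $Z_{\rm sing}$ and each set $\tilde\pi(E_i)\cap Z$ that differs from $Z$. By generic smoothness we may enlarge $Z'$ so that every stratum of $\sum E_i$ contained in $\tilde\pi^{-1}(Z)$ is submersive over $Z\setminus Z'$. Fix $y\in Z\setminus Z'$ and write $H=H(y)$.

**Upper bound.** We claim that, for all $s$ and all sufficiently small $r$,
$$\mu_\Delta\{\psi<-s,\ |z-y|<r\}\le H^Ne^{-s}r^{2l}. \tag{7.3}$$
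Work in finitely many fixed normal crossing charts. Let $x_J$ be a set of $l$ chart coordinates and $z_L$ a set of $l$ ambient coordinates. Let $J'$ index those divisor coordinates $x_i$ for which $i\in J$ or $\tilde\pi(E_i)\not\supset Z$. Put
$$g_{J,L}=\det(\partial z_L/\partial x_J)\prod_{i\in J'}x_i .$$
By the choice of $Z'$, these functions have no common zero on $\tilde\pi^{-1}(Z\setminus Z')$. The Łojasiewicz inequality gives $\max|g_{J,L}|\ge H^{-N}$ on $\tilde\pi^{-1}(y)$.

By the inverse function theorem, after increasing $N$, this fibre is covered by at most $H^N$ balls of the following kind. On each, some map $(z_L,x_{J^c})$ is injective with Jacobian at least $H^{-N}$, and $|x_i|\ge H^{-N}$ for $i\in J'$. For small $r$ these balls cover the preimage of $\{|z-y|<r\}$.

In these coordinates, integration in $z_L$ contributes at most $Ar^{2l}$. The divisor coordinates outside $J'$ satisfy $d_i<\lambda_i$, except that $d_0=\lambda_0$. Integration in these variables over a bounded polydisc gives
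$$\int_{\{\prod|x_i|^{2d_i}<\sigma\}}\prod|x_i|^{2\lambda_i-2}\,dV\le A\sigma .$$
To see this, integrate first in $x_0$ if it occurs, and use Chebyshev's inequality if it does not. Taking $\sigma=H^Ne^{-s}$ proves (7.3).

**Lower bound.** By submersivity of the strata, $E_0\cap\tilde\pi^{-1}(y)$ contains a point lying on no other $E_i$. In suitable coordinates centred there, $|z-y|=O(|x_0|+|x_1|+\dots+|x_l|)$. Suppose $s\to\infty$ with $r^{2\lambda_0}$ a fixed multiple of $e^{-s}$. The set in (7.3) then contains the image of a polydisc in which $x_0,\dots,x_l$ have radii comparable to $r$ and the other radii are fixed. Its measure is therefore at least a positive multiple of $e^{-s}r^{2l}$.

Finally put $\kappa=1+l/\lambda_0$ and $b=\kappa\lambda_0$, and replace $\psi$ by $\kappa\psi$. Then $W_t$ is the set in (7.3) with $s=(t+\Lambda)/\kappa$ and $r^2=e^{-t/b}$. For these values $e^{-s}r^{2l}=e^{-t}e^{-\Lambda/\kappa}$, which proves (b). ∎

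## 8. Proof of Theorem A

Since $\theta^n\le A\omega_X^n$, Lemma 3.1 applies to solutions of (1.1) normalized by $\sup\varphi=0$. By compactness of $Y_0$, it remains to prove the following.

**Theorem 8.1.** *Let $y_0$ be of klt type and let $V$ be as in Lemma 7.2. Every $(M,\gamma)$-stable $\varphi\in\mathrm{PSH}(X,\theta)$ satisfies*
$$\sup_{B(y,r)}\varphi\le\varphi(y)+Cr^a\qquad(y\in V,\ 0<r\le1).$$

*Proof.* We may assume that $U$ has Euclidean diameter less than $1$. Let $c>0$ be small and $\delta=c^{1/\gamma}$. Lemma 4.1 gives $\Phi$ and $\tau=Ac$ with
$$|\Phi-R|\le\tau,\qquad\theta+dd^c\Phi\ge-\tau\omega_X .$$
The function $(\Phi+\tau\psi_0)/(1+\tau)$ is $\theta$-psh and is at most $\varphi^\delta+C\tau$. By stability,
$$\Phi+\tau\psi_0\le\varphi+C_1\tau. \tag{8.1}$$

**Step 1: an estimate on each fibre.** Fix $y\in V$ and write $H=H(y)$. We claim that
$$\Lambda:=\inf_{\pi^{-1}(y)}\frac{R-\varphi(y)}{\tau}\le N\log(H/c)+C. \tag{8.2}$$
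In case (a) of Lemma 7.2, this follows from (8.1).

In case (b), put $k=2\varepsilon/\tau$, and let $q=A|z-y|^2$ satisfy $dd^cq\ge2\omega$. Then $\varphi+q$ and $\Phi+\tau\psi_0+q$ are psh near $\bar U$. Choose smooth psh functions $g_j\downarrow\varphi+q$ with $g_j(y)\le\varphi(y)+\tau$. Define
$$G_j=\frac{\varepsilon}{\tau}\big(\Phi+\tau\psi_0+q-g_j\big)+\psi_1-\varepsilon C_1,\qquad\Psi_j=\max\big(G_j,\ b\log|z-y|^2\big)-1 .$$
By (8.1), $\Psi_j\le-1$. With $u_j=kg_j/2$, the function $u_j+\Psi_j$ is psh.

Since $\Phi$ is bounded, $G_j\le\varepsilon\psi_0+\psi_1+O(1)$. Thus $\Psi_j(y)=-\infty$, and the lower bound in Lemma 7.2 shows that $e^{-\Psi_j}$ is not integrable near $y$.

For a bound in the other direction, note that the infimum defining $R$ may be restricted to $t\ge\delta e^{-2M/c}$. Also $\varphi^t(x')\ge\varphi^{t/2}(x)$ when $d_X(x,x')\le t/2$. Hence $R(x')\ge R(x)-c\log2$ for $x'$ near $x$. It follows that, in a neighbourhood of $y$,
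$$G_j\ge\varepsilon\psi_0+\psi_1+\varepsilon\Lambda-C,$$
with $C$ independent of $j$. We may assume $\varepsilon\Lambda\ge C$, since otherwise (8.2) holds.

Lemmas 7.1 and 7.2 now give $F_j\in\mathcal O(U)$ with $F_j(y)=1$ and
$$\int_U|F_j|^2e^{-kg_j}d\mu_\Delta\le CH^Ne^{-\Lambda/A}e^{-k\varphi(y)} .$$
Pass to a limit $F$. By Fatou's lemma, (7.1), and the bound $kq\le A$ on $B(y,1/k)$,
$$\int_{B(y,1/k)}|F|^2e^{-k\varphi}d\mu\le CH^Ne^{-\Lambda/A}e^{-k\varphi(y)} .$$
Since $F(y)=1$, Proposition 6.1 gives $1\le Ck^NH^Ne^{-\Lambda/A}$. This proves (8.2).

**Step 2: a pointwise Hölder estimate.** By (8.2) there are $x\in\pi^{-1}(y)$ and $t\le\delta$ with
$$\big(\varphi^t(x)-\varphi(y)\big)+c\log(\delta/t)\le c\,\big(N\log(H/c)+C\big).$$
Both terms on the left are nonnegative. Therefore
$$t\ge(c/H)^N/C,\qquad\varphi^t(x)\le\varphi(y)+Cc\log(H/c).$$
By Proposition 5.1, after increasing $N$ and $C$,
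$$\sup_{B(y,r)}\varphi\le\varphi(y)+Cc\log(H/c)\qquad\text{for } r=(c/H)^N/C .$$
Solving for $c$ gives
$$\sup_{B(y,r)}\varphi\le\varphi(y)+C\,H(y)\,r^a. \tag{8.3}$$
This holds for all $r\in(0,1]$: if the resulting $c$ is not small, it follows from $|\varphi|\le M$.

**Step 3: removing $H$.** Let $x\in\pi^{-1}(V)$ and let $r$ be small. By Lemma 2.1 there is $x'\in\pi^{-1}(V)$ such that $\rho=r+d_X(x,x')$ satisfies $H(\pi x')\rho^a\le Ar^{a'}$. Convexity, (4.1), and (8.3) at $\pi(x')$ give
$$\begin{aligned}m_i(x,2r)-m_i(x,r)&\le m_i(x,2A\rho)-m_i(x,A\rho)\\&\le\varphi^{A'\rho}(x')-\varphi(x')+A'\rho\ \le\ Cr^{a'} .\end{aligned}$$
Summing over the radii $2^{-j}r$ yields $\varphi^r(x)\le\varphi(x)+Cr^{a'}$. One more application of Proposition 5.1 finishes the proof. ∎

## 9. Degenerating metrics and distances

**Proof of Theorem B.** Choose $X$ to dominate $X'$. The function $\psi_0$ descends to $X'$, where $\pi'^*\omega+dd^c\psi_0\ge\varepsilon_0\omega'$ for some $\varepsilon_0>0$. So §§3–4 apply on $X'$, and $\varphi$ is stable with constants independent of $s$.

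Let $\varphi_0$ be the largest $\pi'^*\omega$-psh function below $\varphi$. It is stable for $\pi'^*\omega$. Indeed, if $\psi\le\varphi_0^\delta$ is $\pi'^*\omega$-psh, then $\psi-M\delta^\gamma\le\varphi$, and hence $\psi-M\delta^\gamma\le\varphi_0$. Since $X\to X'$ is Lipschitz, $\varphi_0$ is also stable on $X$. By Theorem 8.1 it is uniformly Hölder. This settles the case $s=0$.

Let $s>0$ and $\lambda=s/(s+\varepsilon_0)$. The function $(1-\lambda)\varphi+\lambda(\psi_0-M)$ is $\pi'^*\omega$-psh and lies below $\varphi$, so it lies below $\varphi_0$. Hence $\varphi\le\varphi_0+Cs-As\psi_0$. Averaging over coordinate balls of radius $s^N/A$ and using the submean inequality gives
$$0\le\varphi-\varphi_0\le s\,\big(C+A\log(1/s)\big). \tag{9.1}$$

It suffices to show that, for all small $c$,
$$\varphi^r-\varphi\le Cc\log(1/c)\qquad\text{for } r=c^N/C .$$
For $c\ge s$ this follows from (9.1) and the Hölder bound for $\varphi_0$.

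For $c<s$, take $\delta=c^{1/\gamma}$ and let $\Phi$ and $\tau=Ac$ be given by Lemma 4.1 for $\vartheta_s$. Since $\vartheta_s+dd^c\varphi_0\ge s\omega'$, the function $(s\Phi+\tau\varphi_0)/(s+\tau)$ is $\vartheta_s$-psh. It is at most $\varphi^\delta+\tau$, hence at most $\varphi+Cc$ by stability. Together with (9.1), this gives
$$R-\varphi\le c\,\big(C+A\log(1/c)\big).$$
We conclude as at the start of Step 2 in §8. ∎

**Proof of Corollary C.** Take $\pi$ to be an isomorphism over $Y_{\rm reg}$. We first follow Li [Li]; see also [Da, §5]. By Theorem A, $\varphi$ is $\alpha$-Hölder on $X$. Integrating by parts against a cutoff gives
$$\int_{B(x,r)}T\wedge\omega_X^{n-1}\le Cr^{2n-2+\alpha}.$$
For $x_0\in Y^\circ$, the function $u=d_T(x_0,\cdot)$ satisfies $i\partial u\wedge\bar\partial u\le AT$ almost everywhere on $Y^\circ$. Proper analytic sets are removable for $W^{1,2}$. Morrey's lemma, applied to the truncations of $u$, therefore shows that $u$ extends to $X$ with
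$$|u(x)-u(x')|\le C\,d_X(x,x')^{\alpha/2}. \tag{9.2}$$

Next we show that $u$ is constant on the fibres of $\pi$. Let $D$ be a small embedded disc in a fibre. Let $D_j\to D$ be generic parallel discs, which meet the complement of $Y^\circ$ in discrete sets. For a cutoff $\chi\ge0$ on the disc,
$$\int_{D_j}\chi\,i\partial u\wedge\bar\partial u\le A\int_{D_j}\big(\chi\theta+\varphi\,dd^c\chi\big)\longrightarrow0,$$
because $\theta|_D=0$ and $\varphi$ is continuous on $X$ and constant on $D$. So $u|_D$ is constant. Fibres are connected by chains of curves, so $u$ is constant on each fibre.

Now (2.2) and (9.2) give $|u(x)-u(x')|\le Cd_Y(\pi x,\pi x')^{a\alpha/2}$. Taking $x_0=x$ proves the corollary. ∎

For Kähler spaces, Guo–Song–Sturm [GSS1] pass from Hölder potentials to Hölder distances by a different argument.

**Proof of Corollary D.** We use the standard set-up [Gi]. The flow exists for all time. By the base point free theorem there is a bimeromorphic holomorphic map $\pi':X'\to Y$ onto the canonical model, which is projective with canonical, hence klt, singularities. There are a Kähler metric $\omega_Y$ on $Y$ and a smooth volume form $\Omega$ on $X'$ with $\pi'^*\omega_Y=dd^c\log\Omega$. The flow takes the form
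$$\omega(t)=(1-e^{-t})\,\pi'^*\omega_Y+e^{-t}\omega_0+dd^c\varphi,\qquad\omega(t)^n=e^{\varphi+\dot\varphi}\,\Omega,\qquad\varphi(0)=0 .$$
The maximum principle gives $\varphi\le C$. Moreover,
$$(\partial_t-\Delta_{\omega(t)})\big((e^t-1)\dot\varphi-\varphi-nt\big)=-\operatorname{tr}_{\omega(t)}\omega_0<0,$$
so $\dot\varphi\le C$ for $t\ge1$. Thus $\omega(t)^n\le C\Omega$.

For $t\ge1$, apply Theorem B to $\omega(t)/(1-e^{-t})$, with $\omega'=\omega_0$ and $s=1/(e^t-1)$. The potentials have uniformly bounded Hölder seminorms. The proof of (9.2) then gives $d_{\omega(t)}\le Cd_{\omega_0}^{\alpha/2}$. For $t\le1$ the metrics are uniformly equivalent.

This bounds the diameters and, for each radius, the number of balls needed to cover $X'$. Gromov's criterion gives precompactness. ∎
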